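# The h-principle for Engel structures and all plane fields of maximal growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that 2-plane fields of maximal growth satisfy the parametric, relative, $C^0$-dense h-principle on every manifold of dimension at least four. In particular, formally homotopic Engel structures are homotopic, and the space of Cartan's $(2,3,5)$ distributions has the weak homotopy type of its formal counterpart. The same method proves the h-principle for free maps in the critical dimension.

## 1. Introduction

In his study of Cartan geometries, McKay [Mc] asks which compact 5-manifolds carry a nondegenerate 2-plane field, the structure underlying Cartan's $G_2$-geometry. He also asks whether any two such fields can be deformed into each other. In dimension four the corresponding classification problem is a central open problem of Engel topology [EM, Intrigue F], [CPP]. We reduce these problems to homotopy theory in all dimensions $n\ge4$.

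Let $\mathfrak f=\bigoplus_{j\ge1}\mathfrak f_j$ be the free real Lie algebra on $x_1,x_2$. Given $n\ge 4$, define $r\ge3$ by
$$\dim\mathfrak f_{<r}<n\le\dim\mathfrak f_{\le r}.$$
For a 2-plane field $D$ on an $n$-manifold $M$, let $D^j$ be spanned by the brackets of at most $j$ sections of $D$. We say that $D$ has *maximal growth* if $\operatorname{rank}D^j=\dim\mathfrak f_{\le j}$ for $j<r$ and $D^r=TM$. For $n=4$ these are the Engel structures. For $n=5$ they are the $(2,3,5)$ distributions, which McKay calls nondegenerate.

Write $\mathfrak f(D)$ for the bundle of free Lie algebras generated by the fibres of $D$. A *formal structure* is a flag of subbundles $0=D^0\subset D^1\subset\dots\subset D^r=TM$, with $D=D^1$ of rank two, together with surjective bundle maps
$$B_j:\mathfrak f_j(D)\to D^j/D^{j-1}$$
that are bijective for $j<r$, with $B_1$ the identity. A plane field of maximal growth defines a formal structure through the Lie bracket, and such formal structures are called *holonomic*. For $n=4,5$ these are the formal structures of [CPPP] and [DH].

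Manifolds are smooth and without boundary. Spaces of sections carry the compact-open $C^\infty$ topology.

**Theorem A.** *Let $\dim M\ge4$. The map from the space of 2-plane fields of maximal growth on $M$ to the space of formal structures is a weak homotopy equivalence.*

*More precisely, consider a smooth family of formal structures, parametrized by a manifold $K$ and holonomic near a closed set $Z\subset M\times K$. It is homotopic to a holonomic family by a homotopy that is fixed near $Z$ and moves the plane fields arbitrarily little in $C^0$.*

**Corollary.**

1. *Engel structures, and families of them, are homotopic through Engel structures if and only if they are formally homotopic. In particular, there are no tight classes in the sense of [CPP].*
2. *A 5-manifold carries a $(2,3,5)$ distribution if and only if $TM\cong\xi\oplus\Lambda^2\xi\oplus(\xi\otimes\Lambda^2\xi)$ for some rank two bundle $\xi$. Two such distributions can be deformed into each other if and only if they are formally homotopic. On $S^2\times S^3$ there are infinitely many deformation classes.*
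3. *Every parallelizable manifold of dimension at least four carries a 2-plane field of maximal growth.*

### Previous results

On open manifolds the weak homotopy equivalence is a case of Gromov's theorem [Gr]. On closed manifolds the best results were the following.

* **Dimension four.** Vogel [Vo] proved that parallelizable 4-manifolds carry Engel structures. Casals, Pérez, del Pino and Presas [CPPP] proved surjectivity on homotopy groups. Injectivity was known within two special classes, the loose [CPP] and the overtwisted [PV] structures. It was open in general, even on $\pi_0$.
* **Dimension five.** Dave and Haller [DH] solved the formal existence problem for orientable manifolds and posed the h-principle as an open problem. A preprint of Adachi [Ad] states the existence and $\pi_0$-classification results. Our proof is independent of it, and also gives the relative statement and all higher homotopy groups.
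* **General dimension.** Martínez-Aguinaga [MA] proved the complete h-principle for maximal growth distributions of rank at least three. He also showed that in rank two the relation is never ample, so Gromov's convex integration theorem does not apply to it.

Part 3 of the Corollary settles the remaining case of the question of Kazarian and Shapiro (see [MA]) on maximal growth distributions on parallelizable manifolds. By Theorem A and [MA], contact structures on 3-manifolds [Be] are the only case, in any rank $\ge2$ and any dimension, in which the maximal growth condition violates the h-principle.

The method also settles a problem of Gromov. A map $M^n\to\mathbb R^{n'}$ is *free* if its first and second partial derivatives are linearly independent at each point. This forces $n'\ge n(n+3)/2$. Gromov and Eliashberg proved the h-principle when the inequality is strict (see [Gr]). In the critical dimension, closed manifolds have been treated through examples, most recently in [DL] and [FI].

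**Theorem B.** *For $n\ge2$, free maps $M^n\to\mathbb R^{n(n+3)/2}$ satisfy the parametric, relative, $C^0$-dense h-principle. In particular, such a map exists if and only if $TM\oplus S^2TM$ is trivial.*

### Method

As in [MA], we use frames and correct one order of derivatives at a time. Below the top order, Gromov's convex integration suffices.

At the top order, a pure derivative may be confined to a half-space, and then so is the mean of any oscillation in one phase. Lemma 3 removes this restriction by using a second phase inside thin slabs. In dimensions four and five, the second phase has frequency $\delta^{-2}$ in a slab of width comparable to $\delta$, and the resulting model problem lives on the Grushin cylinder.

## 2. Brackets and jets

Let $\mathfrak g$ be the vector space $\mathfrak f_{\le r}$. Call a linear map $\mathfrak g\to\mathbb R^n$ *admissible* if it is surjective and its restriction to $\mathfrak f_{<r}$ is injective. The admissible maps form an open set $\Omega$. For a vector $a$ and a covector $\ell$, we write $a\otimes\ell$ for the map $P\mapsto\ell(P)a$.

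We work on an open set $Q\subset\mathbb R^n\times\mathbb R^d$. The second factor consists of parameters, and vector fields and jets refer to the first factor. For a pair of vector fields $X=(X_1,X_2)$, define
$$E_X:Q\to\operatorname{Hom}(\mathfrak g,\mathbb R^n),\qquad E_X(P)=P(X_1,X_2).$$
The pair spans a plane field of maximal growth exactly when $E_X$ takes values in $\Omega$.

Let $\mathcal A=\mathbb R\langle x_1,x_2\rangle$ be the enveloping algebra of $\mathfrak f$. Define linear operators $d_1,d_2$ on $\mathcal A$ by
$$w=\text{constant}+(d_1w)x_1+(d_2w)x_2 .$$
Each $w\in\mathcal A$ gives a differential operator $w(X)$. Applying $P(X)$ to the coordinate functions gives
$$E_X(P)=(d_1P)(X)\,X_1+(d_2P)(X)\,X_2, \tag{1}$$
where the operators act componentwise on the functions $X_i:Q\to\mathbb R^n$.

Let $U_k\subset\mathcal A$ be spanned by the products of at most $k$ elements of $\mathfrak f$. For $w\in U_k$, the operator $w(X)$ has order at most $k$. Define graded subspaces
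$$F_k=\{P\in\mathfrak g:\ d_1P,\ d_2P\in U_k\}.$$
Then $\mathfrak f_1=F_0\subset F_1\subset\dots\subset F_{r-1}=\mathfrak g$, and $\mathfrak f_{\le k+1}\subset F_k$.

Write $w^{ab}$ for the commutative polynomial defined by $w$. It vanishes when $w$ is a Lie element of degree at least two. Consequently the elements
$$e_j=(\operatorname{ad}x_1)^{r-2-j}(\operatorname{ad}x_2)^j[x_1,x_2]\in\mathfrak f_r,\qquad 0\le j\le r-2,$$
satisfy
$$(d_2e_j)^{ab}=x_1^{r-1-j}x_2^j. \tag{2}$$
Elements of $U_{r-2}$ give commutative polynomials of degree at most $r-2$. So the $e_j$ are independent modulo $F_{r-2}$, and
$$\dim\mathfrak g/F_{r-2}\ge2. \tag{3}$$

Fix $1\le k\le r-1$. For $i\in\{1,2\}$ and a linear form $\lambda$ on $\mathbb R^n$, define $\ell_{i,\lambda}(X)\in F_k^*$ at a point $z$ by
$$\ell_{i,\lambda}(X)(P)=\Big((d_iP)(X)\,\frac{(\lambda-\lambda(z))^k}{k!}\Big)(z).$$
This is the symbol of order $k$ of $(d_iP)(X)$, evaluated at $\lambda$. It vanishes for $P\in F_{k-1}$.

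**Lemma 1.**

*(a) The form $\ell_{i,\lambda}(X)$ is a smooth function of the $(k-1)$-jet of $X$, and $E_X|_{F_k}$ is a smooth function of the $k$-jet. Adding $a\,(\lambda-\lambda(z))^k/k!$ to $X_i$, with $a\in\mathbb R^n$, adds $a\otimes\ell_{i,\lambda}(X)$ to $E_X|_{F_k}$ at $z$.*

*(b) Suppose that $E_X$ is injective on $F_{k-1}\cap\mathfrak f_{<r}$ at $z$. Let $\Lambda$ be a set of linear forms whose $k$-th powers span the homogeneous polynomials of degree $k$. Then the $\ell_{i,\lambda}(X)$, for $i=1,2$ and $\lambda\in\Lambda$, span $(F_k/F_{k-1})^*$ at $z$.*

*Proof.* Let $P\in F_k$ be homogeneous and put $w_i=d_iP$. Let $\Delta$ be the coproduct of $\mathcal A$. Since $P$ is primitive,
$$P\otimes1+1\otimes P=\sum_l(\Delta w_l)(x_l\otimes1+1\otimes x_l).$$
Applying $d_j\otimes d_i$ gives
$$(d_j\otimes1)\Delta w_i=-(1\otimes d_i)\Delta w_j. \tag{4}$$

Let $C$ be the span of the elements $(1\otimes\mu)\Delta w_i$, for $\mu\in\mathcal A^*$ and $i=1,2$. It is graded, has degrees less than $r$, and contains $w_1,w_2$. Coassociativity and cocommutativity give $\Delta C\subset C\otimes C$. We have $\Delta U_k\subset\sum_lU_l\otimes U_{k-l}$, and $d_i$ kills $U_0$. So (4) implies
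$$d_jC\subset C\cap U_{k-1}. \tag{5}$$

We claim that for $w\in C$, the functional $f\mapsto(w(X)f)(z)$ depends polynomially on the $(k-1)$-jet of $X$ at $z$, and on no higher derivatives. Use induction on the degree of $w$. It suffices to test on constants, on coordinate functions, and on products of two functions vanishing at $z$. Constants are immediate. For products, the Leibniz rule and $\Delta C\subset C\otimes C$ reduce the claim to elements of smaller degree. On the coordinate functions, an element $w$ of positive degree gives $\sum_j(d_jw)(X)X_j$, to which (5) and the induction hypothesis apply. This proves the claim, and (a) follows from (1).

For (b), let $s_i(P)$ be the class of $w_i$ in $U_k/U_{k-1}=S^k\mathfrak f$. Apply the iterated coproduct $\mathcal A\to\mathcal A^{\otimes k}$ to $w_i$ and discard the constant term in each factor. The result is, up to a nonzero factor, the symmetric tensor representing $s_i(P)$. It lies in
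$$C^{\otimes k}\cap\mathfrak f^{\otimes k}=(C\cap\mathfrak f)^{\otimes k}.$$
By (5), therefore, $s_i(P)\in S^k(F_{k-1}\cap\mathfrak f_{<r})$. By linearity this holds for all $P\in F_k$.

The symbol of order $k$ of $(d_iP)(X)$ is $(S^kE_X)(s_i(P))$. If all $\ell_{i,\lambda}(X)(P)$ vanish, then both symbols vanish. Injectivity gives $s_1(P)=s_2(P)=0$, that is, $P\in F_{k-1}$. ∎

Recall that a subset of an affine space is *ample* if each of its path components has the whole space as convex hull. Preimages of ample sets under affine surjections are ample. The invertible matrices are ample among the $p\times p$ matrices when $p\ge2$ (see [MA, §3]).

**Lemma 2.** *Let $E\in\Omega$, let $W\subset F_{r-2}$ be a subspace, and let $\mathcal E$ be the affine space of linear maps $\mathfrak g\to\mathbb R^n$ that agree with $E$ on $W$. The component of $E$ in $\Omega\cap\mathcal E$ has convex hull $\mathcal E$.*

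*Proof.* Choose $S=\mathfrak f_{<r}\oplus S_r$, with $0\ne S_r\subset\mathfrak f_r$, such that $E|_S$ is bijective. This is an open condition on $S_r$. By (3), we may assume that the image of $S_r$ in $\mathfrak g/F_{r-2}$ has dimension at least $\min(2,\dim S_r)$. Then
$$p:=\dim S/(S\cap W)\ \ge\ \min(2,\dim S_r)+\dim\mathfrak f_{<r}/(\mathfrak f_{<r}\cap W).$$
A map $E'\in\mathcal E$ is admissible whenever the induced map $S/(S\cap W)\to\mathbb R^n/E(S\cap W)$ is invertible. This $p\times p$ matrix is a surjective affine function of $E'$, and is invertible at $E$. This settles the case $p\ge2$.

Otherwise $\dim S_r=1$ and $\mathfrak f_{<r}\subset W$. Then $E'\in\mathcal E$ is inadmissible exactly when its image lies in the hyperplane $E(\mathfrak f_{<r})$. Such maps form either the empty set or an affine subspace of codimension $\dim\mathfrak g/W\ge2$. ∎

## 3. The cell lemma

On the cylinder $\mathbb R\times S^1$, with coordinates $\tau$ and $\theta\in\mathbb R/2\pi\mathbb Z$, consider the pair of vector fields
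$$V^0=(\partial_\tau,\partial_\theta)\quad\text{if }r\ge4,\qquad V^0=(\partial_\tau,\tau\partial_\theta)\quad\text{if }r=3.$$
A bar denotes the mean over $\theta$. For any pair $V$ of vector fields on the cylinder, and any pair $b=(b_1,b_2)$ of $\mathfrak f_r$-valued functions, define an $\operatorname{End}(\mathfrak f_r)$-valued function by
$$(L_Vb)(P)=(d_1P)(V)\,b_1+(d_2P)(V)\,b_2 .$$
For $P\in\mathfrak f_r$ put $\ell^0(P)=(d_2P)^{ab}(1,0)$. By (2), $\ell^0(e_0)=1$ and $\ell^0(e_j)=0$ for $j>0$.

**Lemma 3.** *Let $\mathcal B\subset\mathfrak f_r$ be a ball centred at $0$, of any radius. There are pairs $b^v(\tau,\theta)$ and $\mathfrak f_r$-valued functions $\kappa^v(\tau)$, depending smoothly on $v\in\mathcal B$ and vanishing when $v=0$ or $|\tau|\ge3/4$, such that*
$$\int\kappa^v\,d\tau=v\qquad\text{and}\qquad I+L_{V^0}b^v+\kappa^v\otimes\ell^0\ \text{ is everywhere invertible.}$$

With $b=0$, invertibility would force $\ell^0(\kappa)>-1$. The point of the lemma is that $\ell^0(v)$ may be arbitrarily negative. The analogous statement for $r=2$, the contact case, is false by Stokes' theorem.

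*Proof.* Write $L=L_{V^0}$. We first reduce to the following statement.

$(*)$ *For every $R>0$ there is a smooth path $(b_\sigma,\kappa_\sigma)$, $0\le\sigma\le1$, starting at zero and supported in $|\tau|\le1/2$, with $\kappa_\sigma$ independent of $\theta$ and $I+Lb_\sigma+\kappa_\sigma\otimes\ell^0$ everywhere invertible, such that $\mu(\sigma)=\ell^0(\int\kappa_\sigma\,d\tau)$ satisfies $\mu\le0$ and $\mu(1)\le-R$.*

Assume $(*)$, and take $R\ge\sup_{\mathcal B}|\ell^0|$. Choose a smooth $\rho\ge0$ supported in $(1/2,3/4)$ with integral $1$. Choose a smooth function $\sigma(v)\in[0,1]$ with $\sigma(0)=0$, equal to $1$ whenever $|\ell^0(v)|\max\rho\ge1/2$. Put
$$b^v=b_{\sigma(v)},\qquad \kappa^v=\kappa_{\sigma(v)}+\rho\cdot\Big(v-\int\kappa_{\sigma(v)}\,d\tau\Big).$$
On the support of $\rho$, the determinant in question is $1+\rho\,\big(\ell^0(v)-\mu(\sigma(v))\big)\ge1/2$. Elsewhere it is nonzero by $(*)$. It remains to prove $(*)$.

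**Case $r\ge4$.** Put $m=r-1$. By (2),
$$L(0,h)(e_j)=\partial_\tau^{m-j}\partial_\theta^jh,\qquad j=0,1,2. \tag{6}$$
Let $\chi(\tau)$ be a cutoff supported in $(-1/2,1/2)$ and equal to $1$ near $0$. Take $b=(0,h)$, where
$$h=\chi(\tau)\left[\frac{\tau^{m-1}}{(m-1)!}\Big(2\epsilon\sin\theta\;e_2+\frac{\epsilon^2}{2}\sin2\theta\;e_0\Big)-\frac{\tau^{m-2}}{(m-2)!}\,\epsilon\cos\theta\;e_0\right].$$
Fix $\epsilon>0$ so small that $\|Lb\|<1$, and put $A=I+Lb$. At $\tau=0$,
$$Ae_0=e_0,\qquad Ae_1=e_1+2\epsilon\cos\theta\,e_2+\epsilon^2\cos2\theta\,e_0,\qquad Ae_2=e_2+\epsilon\cos\theta\,e_0 .$$
Since $\cos2\theta-2\cos^2\theta=-1$, the constant vector $p=e_1-\frac12\epsilon^2e_0$ satisfies
$$A^{-1}p=e_1-2\epsilon\cos\theta\,e_2+\tfrac12\epsilon^2e_0\qquad\text{at }\tau=0.$$
Thus $\ell^0(p)<0$, whereas $\ell^0(A^{-1}p)>0$ for all $\theta$ and all $\tau$ in a small interval about $0$. For any function $\rho_1(\tau)\ge0$ supported in that interval,
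$$\det(A+\rho_1\,p\otimes\ell^0)=\det A\cdot\big(1+\rho_1\,\ell^0(A^{-1}p)\big)\ne0 .$$
Choose $\rho_1$ with integral at least $2R/\epsilon^2$. Move linearly from $(0,0)$ to $(b,0)$, and then to $(b,\rho_1p)$. A smooth parametrization of this path satisfies $(*)$.

**Case $r=3$.** Now $e_0,e_1$ is a basis of $\mathfrak f_3$. We have $d_2e_0=x_1^2$ and $d_2e_1=x_2x_1-[x_1,x_2]$, so
$$L(0,h)(e_0)=h_{\tau\tau},\qquad L(0,h)(e_1)=\partial_\theta(\tau h_\tau-h). \tag{7}$$
The field $[V_1^0,V_2^0]=\partial_\theta$ commutes with both $V_i^0$. Hence, for every $\mathfrak f_3$-valued function $f$ and every $P\in\mathfrak f_3$,
$$L(V_1^0f,V_2^0f)(P)=P(V^0)f=0. \tag{8}$$

The Bessel function
$$J(\beta)=\frac1{2\pi}\int_0^{2\pi}\cos(\theta-\beta\sin\theta)\,d\theta$$
has $J(0)=0$ and $J'(0)=1/2$. Fix $\epsilon\in(0,1)$ with $J'>0$ on $[0,\epsilon]$. Choose two smooth functions of $u\ge0$:

* $a(u)$, equal to a constant $a_0>0$ near $0$, vanishing for $u\ge1/8$, and with $|a'|<1$;
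* $\beta_0(u)$, nonincreasing and compactly supported, with $\beta_0(0)=\epsilon$.

Put $\beta(u)=\beta_0(u/\eta^2)$, where $\eta>0$ is so small that $a=a_0$ on the support of $\beta$. Set
$$\Theta=\theta-\beta(u)\sin\theta,\qquad \Phi(u,\theta)=a(u)\cos\Theta\;e_0+(\Theta-\theta)\,e_1 .$$
Define $h$ by $h_{\tau\tau}=\Phi_u(\tau^2/2,\theta)$ and $h=0$ for $\tau\le-1/2$. Differentiating in $\tau$ verifies that
$$\tau h_\tau-h=\Phi(\tau^2/2,\theta). \tag{9}$$
By (7), the matrix $I+L(0,h)$ has columns $e_0+\Phi_u$ and $e_1+\Phi_\theta$. It is therefore the Jacobian matrix, at $u=\tau^2/2$, of the map
$$(u,\theta)\mapsto(u+a(u)\cos\Theta,\ \Theta).$$
Its determinant is $(1+a'\cos\Theta)(1-\beta\cos\theta)>0$.

We next obtain compact support. By (9), $h=\tau\,\omega(\theta)$ for $\tau\ge1/2$, for some function $\omega$. Let $f(\theta)$ be the primitive of $\omega-\bar\omega$ with mean zero. Let $\chi(\tau)$ be a smooth function equal to $0$ for $\tau\le-1/2$ and to $1$ for $\tau\ge1/2$. Put
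$$b=(0,\,h-\bar h)-\big(V_1^0(\chi f),\,V_2^0(\chi f)\big),\qquad \kappa=\bar h_{\tau\tau}.$$
Both vanish for $|\tau|\ge1/2$. By (7) and (8), $I+Lb+\kappa\otimes\ell^0=I+L(0,h)$, which is invertible.

Finally, $\bar\Phi=a_0J(\beta(u))\,e_0$, so
$$\ell^0\Big(\int\kappa\,d\tau\Big)=a_0\int(J\circ\beta)'(\tau^2/2)\,d\tau=\frac{a_0}{\eta}\int(J\circ\beta_0)'(\tau^2/2)\,d\tau .$$
The last integrand is nonpositive and not identically zero. For small $\eta$ the expression is therefore at most $-R$. Performing the same construction with $(\sigma a,\sigma\beta)$ in place of $(a,\beta)$ gives the path required in $(*)$. ∎

## 4. One step of the construction

**Proposition 4.** *Let $1\le k\le r-1$. Let $X$ be a pair of vector fields on $Q$, and let $E:Q\to\Omega$ be smooth and agree with $E_X$ on $F_{k-1}$. Let $c:Q\to\mathbb R^n$ be smooth with compact support, and let $\ell=\ell_{i,\lambda}(X)$. If $k=r-1$, assume that $i=2$ and that $\lambda(X_1)$ is nowhere zero.*

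*Then there are compact sets $Q'\subset Q$ and $\Omega'\subset\Omega$, and a path $c^s$, $0\le s\le1$, from $c$ to $0$ supported in $Q'$, with the following property. For every small $\delta>0$ there are smooth paths $X^s$ and $\hat E^s$, starting at $X$ and $E$ and constant outside $Q'$, such that, uniformly on $[0,1]\times Q'$:*

1. *$X^s=X+O(\delta)$, and $\ell_{i',\lambda'}(X^s)=\ell_{i',\lambda'}(X)+O(\delta)$ for each $i',\lambda'$;*
2. *$\hat E^s$ takes values in $\Omega'$;*
3. *$\hat E^s=E+(E_{X^s}-E_X)+(c^s-c)\otimes\ell+O(\delta)$ on $F_k$.*

### Proof for $k\le r-2$

We use the standard loop lemma of convex integration, in its relative form ([Gr, §2.4], [Sp, Chapter 2], [DMN]).

> Let $\mathcal V$ be a finite-dimensional vector space, and let $\mathcal O\subset Q\times\mathcal V$ be open and contain $Q\times\{0\}$. Let $\zeta:Q\to\mathcal V$ be smooth with compact support. Suppose that each $\zeta(q)$ lies in the convex hull of the component of $0$ in the fibre $\mathcal O_q$. Then there are loops $\gamma(s,q,\cdot):S^1\to\mathcal O_q$, smooth in all variables and zero for $s=0$ and for $q$ outside a compact set, with $\bar\gamma(1,q)=\zeta(q)$.

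Extend $\ell$ by zero on a fixed complement of $F_k$ in $\mathfrak g$. Take
$$\mathcal V=\mathbb R^n\oplus\operatorname{Hom}(\mathfrak g/F_k,\mathbb R^n),\qquad \mathcal O_q=\{(a,G):E+a\otimes\ell+G\in\Omega\},$$
and $\zeta=(-c,0)$. The hypothesis of the loop lemma follows from Lemma 2, with $W=F_k\cap\ker\ell$. We obtain loops $(a,G)(s,q,\theta)$.

Let $\Gamma$ be the periodic solution with mean zero of $\partial_\theta^k\Gamma=a-\bar a$. Substituting $\theta=\lambda/\delta$, put
$$X_i^s=X_i+\delta^k\Gamma,\qquad \hat E^s=E+a\otimes\ell+G,\qquad c^s=c+\bar a,$$
and leave the other vector field unchanged.

Property 2 holds because the loops do not depend on $\delta$. The $(k-1)$-jet of $X$ changes by $O(\delta)$, and the $k$-th derivative of $X_i$ changes by $(a-\bar a)\otimes\lambda^{\otimes k}+O(\delta)$. Lemma 1(a) gives properties 1 and 3. ∎

### Proof for $k=r-1$

Write $t=\lambda$, regarded as a function on $Q$. The forms $\ell_{i,\lambda}(X)$ now vanish on $\mathfrak f_{<r}$, and
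$$\ell_{i,\lambda}(X)(P)=(d_iP)^{ab}(X_1t,X_2t)\qquad\text{for }P\in\mathfrak f_r. \tag{10}$$
In particular, they depend only on the values of $X$. Since $P^{ab}=0$,
$$(X_1t)\,\ell_{1,\lambda}(X)+(X_2t)\,\ell_{2,\lambda}(X)=0. \tag{11}$$

**Step 1: local phases.** Near each point of $Q$ there is a function $y$ for which the matrix
$$g=\begin{pmatrix}X_1t&X_1y\\X_2t&X_2y\end{pmatrix}$$
is invertible. If $r=3$, we choose $y$ together with a function $\psi$ satisfying
$$X_i\psi+y\,X_it=0,\qquad i=1,2. \tag{12}$$

To do so, put $T=X_1/(X_1t)$ and $T'=X_2-(X_2t)T$, so that $Tt=1$ and $T't=0$. The fields $T,T',[T,T']$ are independent, because $E_X=E$ on $\mathfrak f_{\le2}$. A flow box for $T'$ provides a local function $\psi$ with $T'\psi=0$ and $[T,T']\psi\ne0$. Set $y=-T\psi$. Then (12) holds. Moreover $T'y=[T,T']\psi\ne0$, so $g$ is invertible.

On a slab $|t-t_0|\le\delta$, introduce the fast variables
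$$\tau=\frac{t-t_0}{\delta},\qquad \theta=\begin{cases}y/\delta,&r\ge4,\\[2pt] \big(\psi+(t-t_0)y\big)/\delta^2,&r=3.\end{cases}$$
A *profile* is a smooth function of $(s,q,\tau,\theta,\delta)$, including at $\delta=0$, which is $2\pi$-periodic in $\theta$. Substituting the fast variables turns it into a function on the slab. By the chain rule and (12), $\delta X_i$ acts on profiles as
$$V_i+\delta X_i^{\rm slow},\qquad V_i=(X_it)V_1^0+(X_iy)V_2^0,$$
where $X_i^{\rm slow}$ differentiates only in $q$. Indeed, for $r=3$ we have $\delta X_i\theta=\tau X_iy$.

**Step 2: the effect on brackets.** Let $\tilde X_i=X_i+\delta^{r-1}Y_i$, where the $Y_i$ are $\mathbb R^n$-valued profiles. We claim that
$$E_{\tilde X}(P)-E_X(P)=\begin{cases}O(\delta),&P\in\mathfrak f_{<r},\\[2pt] \sum_i(d_iP)(V)\,Y_i+O(\delta),&P\in\mathfrak f_r,\end{cases} \tag{13}$$
uniformly on compact sets, and uniformly in $t_0$.

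For each coordinate vector field $\partial$, the operator $\delta^{r-1}\partial$ sends profiles to profiles, by a formula independent of $t_0$. For $r=3$ this follows from
$$\delta^2\partial\theta=\partial\psi+y\,\partial t+\delta\tau\,\partial y.$$
Therefore $\delta\tilde X_i=V_i+\delta R_i$, where $R_i$ sends profiles to profiles. Let $w$ be a word of length $j\le r-1$, and let $f$ be a smooth function of $q$ alone. Induction on $j$ gives
$$w(\tilde X)f=w(X)f+\delta^{r-j}\cdot(\text{profile}),$$
$$w(\tilde X)(\delta^{r-1}Y_i)=\delta^{r-1-j}\big(w(V)Y_i+\delta\cdot(\text{profile})\big).$$
Inserting these in (1) proves (13).

**Step 3: the cell lemma in the frame $V$.** At each point $q$, let $\hat g$ be the automorphism $x_i\mapsto\sum_jg_{ij}x_j$ of $\mathcal A$. For a pair $b$, put $(gb)_i=\sum_jg_{ij}b_j$. We have $w(V)=(\hat gw)(V^0)$ and $d_j(\hat gP)=\sum_ig_{ij}\,\hat g(d_iP)$. Together with (10) and (11), these give
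$$L_V(gb)=(L_{V^0}b)\circ\hat g,\qquad \ell^0\circ\hat g=\varphi\,\ell,\qquad\text{where }\varphi=\frac{\det g}{X_1t}\ne0 .$$
Given $v\in\mathfrak f_r$, apply Lemma 3 to $v'=\hat gv/\varphi$ and set
$$b=\hat g^{-1}(g\,b^{v'}),\qquad \kappa=\varphi\,\hat g^{-1}\kappa^{v'}.$$
Then $\int\kappa\,d\tau=v$, and
$$I+L_Vb+\kappa\otimes\ell=\hat g^{-1}\big(I+L_{V^0}b^{v'}+\kappa^{v'}\otimes\ell^0\big)\hat g$$
is invertible. For $(q,v)$ in any given compact set, one ball $\mathcal B$ suffices. These data are then smooth in $(q,v)$ and vanish when $v=0$.

**Step 4: assembling the slabs.** Using a smooth right inverse of $E$, choose a smooth map $v:Q\to\mathfrak f_r$, supported in $Q'=\operatorname{supp}c$, with
$$E(v)-c\in E(\mathfrak f_{<r}).$$
Cover $Q'$ by open sets $O_1,\dots,O_N$ on which Step 1 applies. Choose functions $\chi_\alpha$, compactly supported in $O_\alpha$, with $\sum\chi_\alpha=1$ on $Q'$. We will use different charts in different slabs, so that their phases never interact.

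Apply Step 3 in $O_\alpha$ to the vector $-2Ns\chi_\alpha v$. This gives $b_\alpha(s,q,\tau,\theta)$ and $\kappa_\alpha(s,q,\tau)$, which we extend by zero outside $O_\alpha$. The matrix
$$A_\alpha=I+L_Vb_\alpha+\kappa_\alpha\otimes\ell$$
is invertible. For $j\in\mathbb Z$, let $\alpha(j)\in\{1,\dots,N\}$ be congruent to $j$ modulo $N$. The function
$$\kappa(s,q,u)=\sum_{j\in\mathbb Z}\kappa_{\alpha(j)}(s,q,u-2j)$$
is $2N$-periodic in $u$, with mean $-sv$. Let $H(s,q,u)$ be the periodic solution with mean zero of
$$\partial_u^{r-1}H=\kappa+sv.$$

On the slab $|t-2j\delta|\le\delta$, use the fast variables of the chart $\alpha=\alpha(j)$, with $t_0=2j\delta$. Define
$$X_1^s=X_1+\delta^{r-1}E(b_{\alpha,1}),\qquad X_2^s=X_2+\delta^{r-1}E\big(b_{\alpha,2}+H(s,q,t/\delta)\big).$$
These formulas define smooth vector fields on $Q$, because $b_\alpha$ vanishes for $|\tau|\ge3/4$ and outside $\operatorname{supp}\chi_\alpha$. The fields equal $X$ for $s=0$ and outside $Q'$. Property 1 follows from (10).

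On this slab $H(s,q,t/\delta)=H(s,q,\tau+2\alpha)$. Thus only finitely many profiles occur, and (13) holds uniformly over all slabs. Outside $\operatorname{supp}\chi_\alpha$ the profiles are independent of $\theta$, so no second phase is needed there. By (10), $L_V(0,H)=(\kappa_\alpha+sv)\otimes\ell$. Hence
$$E_{X^s}-E_X=E\circ\big(L_Vb_\alpha+(\kappa_\alpha+sv)\otimes\ell\big)+O(\delta)\qquad\text{on }\mathfrak f_r,$$
and $E_{X^s}-E_X=O(\delta)$ on $\mathfrak f_{<r}$.

Put $c^s=(1-s)c$, and define
$$\hat E^s=E\ \text{ on }\mathfrak f_{<r},\qquad \hat E^s=E\circ A_\alpha+s\,(E(v)-c)\otimes\ell\ \text{ on }\mathfrak f_r .$$
This is smooth, since $A_\alpha=I$ near the boundary of each slab, and it satisfies property 3. It is admissible, since $A_\alpha$ is invertible and $E(v)-c\in E(\mathfrak f_{<r})$. Its values over $Q'$ are given by finitely many continuous $\Omega$-valued functions of
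$$(s,q,\tau,\theta)\in[0,1]\times Q'\times[-1,1]\times S^1,$$
none of which depends on $\delta$. This gives property 2. ∎

## 5. Proof of Theorem A

A *framed formal structure* on $Q$ consists of a pair $X$ and a smooth map $E:Q\to\Omega$ with $E(x_i)=X_i$. It defines a formal structure with $D^j=E(\mathfrak f_{\le j})$. The maps $B_j$ are induced by $E$, using the frame $X$ to identify $\mathfrak f_j(D)$ with $\mathfrak f_j$. This formal structure is holonomic on any open set where $E=E_X$.

**Proposition 5.** *Let $(X,E)$ be a framed formal structure on $Q$, with $E=E_X$ near a closed set $Z\subset Q$. Assume that the first component of $X_1$ is positive. For every compact $\Sigma\subset Q$ there is a homotopy of framed formal structures, compactly supported in $Q\setminus Z$ and changing $X$ arbitrarily little in $C^0$, after which $E=E_X$ near $\Sigma$.*

*Proof.* By induction on $k$, we arrange that $E=E_X$ on $F_k$ near $\Sigma$. For $k=0$ this is given. Suppose that $E=E_X$ on $F_{k-1}$ over a relatively compact open neighbourhood $Q_0$ of $\Sigma$.

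The $k$-th powers of the linear forms in any nonempty open set span all homogeneous polynomials of degree $k$. So we can choose a finite set $\Lambda$ as in Lemma 1(b), close enough to the first coordinate function that $\lambda(X_1)>0$ on $\overline{Q_0}$ for all $\lambda\in\Lambda$. Enumerate the forms $\ell_{i,\lambda}$ as $\ell_1,\dots,\ell_p$. If $k=r-1$, keep only those with $i=2$. By Lemma 1(b) and (11), these forms span $(F_k/F_{k-1})^*$ over $Q_0$.

Let $\chi$ be compactly supported in $Q_0$ and equal to $1$ near $\Sigma$. Using a smooth right inverse of the spanning map, write
$$E=E_X+R+\sum_{\nu=1}^pc_\nu\otimes\ell_\nu(X)\quad\text{on }F_k, \tag{14}$$
where $R=(1-\chi)(E-E_X)|_{F_k}$ and the $c_\nu$ are smooth and compactly supported in $Q_0\setminus Z$. The term $R$ will be held fixed. It vanishes near $\Sigma$, and it vanishes on $F_{k-1}$ throughout $Q_0$.

Apply Proposition 4 on $Q_0\setminus Z$ to $c_1$ and $\ell_1$. Let $E^s$ equal $\hat E^s$ on a fixed complement of $F_k$, and put
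$$E^s=E_{X^s}+R+c_1^s\otimes\ell_1(X^s)+\sum_{\nu>1}c_\nu\otimes\ell_\nu(X^s)\quad\text{on }F_k .$$
Then $E^s=E$ for $s=0$ and outside $Q'$. Properties 1 and 3 give $E^s=\hat E^s+O(\delta)$. By property 2, $E^s$ is admissible for small $\delta$. Also $E^s=E_{X^s}$ on $F_{k-1}$ over $Q_0$, and the positivity conditions on $X_1$ persist for small $\delta$.

Fix such a $\delta$. Then $(X^s,E^s)$ is a homotopy of framed formal structures, and its endpoint satisfies (14) with one term fewer. After $p$ such steps, $E=E_X+R$ on $F_k$. Hence $E=E_X$ on $F_k$ near $\Sigma$. The induction ends at $F_{r-1}=\mathfrak g$. ∎

**Proof of Theorem A.** Choose a locally finite sequence of relatively compact product charts $Q_\mu\subset M\times K$, and compact sets $\Sigma_\mu\subset Q_\mu$ that cover $M\times K$. Arrange that, over the closure of each chart, the plane field projects isomorphically onto the first two coordinates. This remains true provided the successive changes of the plane field are small enough in $C^0$.

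Suppose that the family has been made holonomic near $Z_\mu=Z\cup\Sigma_1\cup\dots\cup\Sigma_{\mu-1}$. Over $Q_\mu$, let $X$ be the frame of $D$ lifting the first two coordinate vectors. Lift each $B_j$ to a map $E:\mathfrak f_j\to D^j$. The lifts form an affine space at each point, and $E_X$ is such a lift near $Z_\mu$. By a partition of unity we may therefore take $E=E_X$ near $Z_\mu$.

Proposition 5 gives a homotopy, compactly supported in $Q_\mu\setminus Z_\mu$, which makes the family holonomic near $\Sigma_\mu$ as well. The supports of these homotopies form a locally finite family, so the homotopies can be concatenated. Each moves the plane fields as little as we wish. This proves the relative statement.

For the weak homotopy equivalence, take a continuous family of formal structures over a $d$-disc, holonomic over the boundary. By the usual smoothing for open relations, we may assume that it is smooth, and radially constant near the boundary. Extend it radially to $K=\mathbb R^d$, and apply the relative statement with $Z=M\times\{|p|\ge1\}$. ∎

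**Proof of the Corollary.** Part 1 follows from Theorem A, since every formal class has a loose representative [CPP, Theorem 1].

For part 2, we have $\mathfrak f_2(\xi)=\Lambda^2\xi$ and $\mathfrak f_3(\xi)=\xi\otimes\Lambda^2\xi$. So a formal structure with $D\cong\xi$ exists exactly when $TM$ has the stated splitting. For closed connected $M$ and orientable $\xi$, this happens if and only if $M$ is spin, its Kervaire semicharacteristic vanishes, and $e(\xi)^2=\frac12p_1(M)$ [DH, Theorem 1(b)]. On $S^2\times S^3$, every Euler class therefore occurs. The Euler class up to sign is a deformation invariant.

For part 3, a trivialization of $TM$ and any fixed element of $\Omega$ define a formal structure. ∎

## 6. Proof of Theorem B

Put $n'=n(n+3)/2$. A formal free map is a section of $J^2(M,\mathbb R^{n'})$ consisting of free 2-jets. The free 2-jets form a fibre bundle over the 1-jets of immersions. Immersions in positive codimension satisfy the parametric, relative, $C^0$-dense h-principle, by the Smale–Hirsch theorem (see [EM]). We may therefore assume that the 1-jet part of our family is the 1-jet of a family of immersions $f$.

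In a chart, let $S=S^2\mathbb R^n$. The formal second derivative is a map $E:S\to\mathbb R^{n'}$ that induces an isomorphism onto $\mathbb R^{n'}/\operatorname{im}df$. Let $\nabla^2f$ be the coordinate Hessian. For a cutoff $\chi$, write
$$\chi\,(E-\nabla^2f)=\sum_\nu c_\nu\otimes\lambda_\nu^2$$
with constant nonzero linear forms $\lambda_\nu$, where the $c_\nu$ vanish wherever the left side does. As in Section 5, it suffices to remove one term $c\otimes\lambda^2$ by a homotopy supported in $\operatorname{supp}c$.

Since $n\ge2$, we can choose linear coordinates beginning with $t=\lambda$ and $y$. Put
$$e_0=\partial_t^2,\qquad e_1=\partial_t\partial_y,\qquad e_2=\partial_y^2,\qquad \ell^0=\lambda^2\in S^*.$$
For $h:\mathbb R\times S^1\to S$, define $Lh\in\operatorname{End}(S)$ by $Lh(e_j)=\partial_\tau^{2-j}\partial_\theta^jh$, and by zero on the other quadratic monomials. This is (6) with $m=2$.

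The reduction to $(*)$ and the first case of Lemma 3 use only (6), the values $\ell^0(e_j)$, and the fact that $L$ is a linear differential operator. They therefore apply unchanged. For $v$ in any given ball of $S$, we get $h^v(\tau,\theta)$ and $\kappa^v(\tau)$, smooth in $v$ and vanishing for $v=0$ or $|\tau|\ge3/4$, such that $\int\kappa^v\,d\tau=v$ and $I+Lh^v+\kappa^v\otimes\ell^0$ is invertible. Extend them from $[-1,1]$ with period $2$ in $\tau$.

Define $v$ by $E(v)-c\in\operatorname{im}df$. Put $h=h^{-2sv}$ and $\kappa=\kappa^{-2sv}$, and let $H$ be the periodic solution with mean zero of $H_{\tau\tau}=\kappa+sv$. Substituting $\tau=t/\delta$ and $\theta=y/\delta$, set
$$f^s=f+\delta^2E(h+H),\qquad E^s=E+\nabla^2f^s-\nabla^2f-s\,c\otimes\ell^0 .$$
Then $j^1f^s=j^1f+O(\delta)$, and
$$E^s=E\circ(I+Lh+\kappa\otimes\ell^0)+s\,(E(v)-c)\otimes\ell^0+O(\delta).$$
Thus $(j^1f^s,E^s)$ lies within $O(\delta)$ of a fixed compact set of free jets over $\operatorname{supp}c$, and is unchanged elsewhere. For small $\delta$ it is a homotopy of formal free maps. At $s=1$ it has removed exactly the term $c\otimes\lambda^2$ from $E-\nabla^2f$. Repeating this over the terms and the charts proves the h-principle.

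Finally, the derivative part of a formal free map is a trivialization of the bundle of second-order tangent vectors, which is isomorphic to $TM\oplus S^2TM$. This gives the existence criterion. ∎

## References

[Ad] J. Adachi, *Existence and classification of the Cartan (2,3,5)-distribution*, arXiv:2511.01890.

[Be] D. Bennequin, *Entrelacements et équations de Pfaff*, Astérisque 107–108 (1983).

[CPP] R. Casals, Á. del Pino, F. Presas, *Loose Engel structures*, Compos. Math. 156 (2020); arXiv:1712.09283.

[CPPP] R. Casals, J. L. Pérez, Á. del Pino, F. Presas, *Existence h-principle for Engel structures*, Invent. Math. 210 (2017); arXiv:1507.05342.

[DH] S. Dave, S. Haller, *On 5-manifolds admitting rank two distributions of Cartan type*, Trans. Amer. Math. Soc. 371 (2019); arXiv:1603.09700.

[DL] R. De Leo, *Free maps in critical dimension on low-dimensional tori and closed surfaces*, and *Free maps in critical dimension on $\mathbb T^m$*, preprints, 2026.

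[DMN] F. van Doorn, P. Massot, O. Nash, *Formalising the h-principle and sphere eversion*, Certified Programs and Proofs, 2023.

[EM] Y. Eliashberg, N. Mishachev, *Introduction to the h-Principle*, Amer. Math. Soc., 2002.

[FI] *Free immersions in critical dimension from Lie groups*, arXiv:2609.24777.

[Gr] M. Gromov, *Partial Differential Relations*, Springer, 1986.

[MA] J. Martínez-Aguinaga, *Existence and classification of maximal growth distributions*, arXiv:2308.10762.

[Mc] B. McKay, *Morphisms of Cartan connections*, arXiv preprint, 2008.

[PV] Á. del Pino, T. Vogel, *The Engel–Lutz twist and overtwisted Engel structures*, Geom. Topol. 24 (2020); arXiv:1712.09286.

[Sp] D. Spring, *Convex Integration Theory*, Birkhäuser, 1998.

[Vo] T. Vogel, *Existence of Engel structures*, Ann. of Math. 169 (2009).
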